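# Fine approximation of convex bodies is governed by sphere packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naszódi, Nazarov and Ryabogin proved that every convex body $K\subset\mathbb R^d$ with centroid at the origin contains a polytope $P\supset(1-\varepsilon)K$ with at most $e^{O(d)}\varepsilon^{-(d-1)/2}$ vertices. We determine the optimal exponential factor for small $\varepsilon$. The worst-case number of vertices is
$$\Delta_d\,(2/\varepsilon)^{(d-1)/2}\exp\big(O(d\varepsilon^{1/140}+\log d)\big),$$
where $\Delta_d$ is the optimal density of sphere packings in $\mathbb R^d$. In particular, for $\varepsilon$ below an absolute constant, the factor $e^{O(d)}$ can be replaced by the decaying factor $C\cdot0.94^d$. On the whole range $0<\varepsilon<1/2$, it can be replaced by $C(3/2)^d$, and by an absolute constant for symmetric bodies.

## 1. Introduction

Throughout, $d\ge2$, $B$ is the closed Euclidean unit ball, and $|\cdot|$ denotes volume or the Euclidean norm. The letter $C$ denotes absolute constants that may change from line to line.

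For a convex body $K\subset\mathbb R^d$ with $0$ in its interior, let $N(K,\varepsilon)$ be the least number of vertices of a polytope $P$ with $(1-\varepsilon)K\subset P\subset K$. Let $N_d(\varepsilon)$ be its supremum over bodies with centroid at the origin, and $N_d^{\rm s}(\varepsilon)$ its supremum over origin-symmetric bodies.

### Previous results

The methods of Dudley [Du] and Bronshtein–Ivanov [BI] give $N_d(\varepsilon)\le d^{O(d)}\varepsilon^{-(d-1)/2}$. Barvinok [Ba] proved $N_d^{\rm s}(\varepsilon)\le(C\varepsilon^{-1/2}\log\frac1\varepsilon)^d$. Naszódi, Nazarov and Ryabogin [NNR] proved
$$N_d(\varepsilon)\le e^{O(d)}\varepsilon^{-(d-1)/2},\qquad 0<\varepsilon<\tfrac12. \tag{1}$$
Arya, da Fonseca and Mount [AFM] gave another proof. To my knowledge, (1) is the best uniform bound known, even for symmetric bodies.

Sharper asymptotics are known for a fixed smooth body [Gr, Bö], but they apply only below a threshold for $\varepsilon$ that depends on the body. The recent papers [HR, Mi] treat the coarse regime, where $1-\varepsilon$ is small.

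### New results

Put $v(K)=\sqrt{|K||K^\circ|}/|B|$. If the centroid or the Santaló point of $K$ is at the origin, then $v(K)\le1$ by the Blaschke–Santaló inequality.

**Theorem 1.** *Let $0<\varepsilon<1/2$. If the centroid or the Santaló point of $K\subset\mathbb R^d$ is at the origin, then*
$$N(K,\varepsilon)\le Cd^4\exp(Cd\varepsilon^{1/140})\,v(K)\,\Delta_d\,(2/\varepsilon)^{(d-1)/2}.$$
*Conversely,*
$$N_d(\varepsilon)\ge N_d^{\rm s}(\varepsilon)\ge\frac{e^{-d\varepsilon}}{4d}\,\Delta_d\,(2/\varepsilon)^{(d-1)/2}.$$

By polarity, the upper bound also holds for facets in place of vertices. For $\varepsilon\le d^{-140}$, the theorem determines $N_d(\varepsilon)$ in terms of $\Delta_d$ up to a factor polynomial in $d$. It also gives
$$\lim_{\varepsilon\to0}\ \limsup_{d\to\infty}\big(\varepsilon^{(d-1)/2}N_d(\varepsilon)\big)^{1/d}=\sqrt2\,\limsup_{d\to\infty}\Delta_d^{1/d}.$$
Thus finding the best base of the exponential in (1) as $\varepsilon\to0$ is equivalent to finding the sphere packing exponent.

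For fixed $\varepsilon\in(0,1)$, define
$$\Lambda(\varepsilon)=(1+a)\log(1+a)-a\log a,\qquad a=\frac{1-\sin\theta}{2\sin\theta},\quad \theta=\arccos(1-\varepsilon).$$
This is the Kabatiansky–Levenshtein exponent for spherical codes of angle $\theta$ [KL].

**Theorem 2.** *For every fixed $\varepsilon$,*
$$\limsup_{d\to\infty}\tfrac1d\log N_d^{\rm s}(\varepsilon)\le\Lambda(\varepsilon)\qquad(0<\varepsilon<1),$$
$$\limsup_{d\to\infty}\tfrac1d\log N_d(\varepsilon)\le\log2+\Lambda(2\varepsilon)\qquad(0<\varepsilon<\tfrac12).$$

**Corollary 3.** *There are absolute constants $C,\varepsilon_0>0$ such that, in every dimension:*

* (a) $N_d(\varepsilon)\le C\cdot0.94^d\,\varepsilon^{-(d-1)/2}$ *for* $0<\varepsilon\le\varepsilon_0$;
* (b) $N_d^{\rm s}(\varepsilon)\le C\,\varepsilon^{-(d-1)/2}$ *for* $0<\varepsilon<1/2$;
* (c) $N_d(\varepsilon)\le C\,(3/2)^d\,\varepsilon^{-(d-1)/2}$ *for* $0<\varepsilon<1/2$.

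The exponents $4$ and $1/140$ are not optimized, and the resulting $\varepsilon_0$ is very small. I do not know whether (b) holds without symmetry on the whole range.

### Results used

Besides textbook facts and the Blaschke–Santaló inequality, we use the following.

**(F1)** (Brenier [Br], McCann [Mc].) For convex bodies $\Omega,\Omega'$ there is a convex $g:\mathbb R^d\to\mathbb R$ with $\nabla g\in\Omega'$ a.e. on $\mathbb R^d$, whose Alexandrov Hessian satisfies $\det D^2g=|\Omega'|/|\Omega|$ a.e. on $\Omega$. Here $g$ is the Brenier potential between the uniform measures, extended to $\mathbb R^d$ as the supremum of its tangent affine functions.

**(F2)** (Vritsiou [V, Theorem 2 with $\beta=1/3$], extending a theorem of Pisier.) Let $\mathcal N(A,A')$ be the least number of translates of $A'$ that cover $A$. If the centroid or the Santaló point of $K$ is at the origin, then after a linear transformation
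$$\mathcal N(K,RB),\ \mathcal N(K^\circ,RB),\ \mathcal N(B,RK),\ \mathcal N(B,RK^\circ)\le\exp(CdR^{-1/3})$$
for all $R\ge R_0$, where $R_0$ is an absolute constant.

**(F3)** (Motzkin–Straus [MS].) Let $\nu$ be a probability vector on the vertices of a graph with independence number $\alpha$. The sum of $\nu_i\nu_j$ over ordered pairs of equal or adjacent vertices is at least $1/\alpha$.

**(F4)** (Grünbaum [Gü].) A closed half-space containing the centroid of a convex body contains at least a $1/e$ fraction of its volume.

**(F5)** (Kabatiansky–Levenshtein [KL].) $\Delta_d\le2^{-0.599d+o(d)}$.

Section 2 reduces approximation to a packing problem for the indefinite form $\langle x-x',y-y'\rangle$, losing only a polynomial factor. Section 3, the main step, compares that problem with Euclidean sphere packing. Section 4 proves Theorem 1, and Sections 5 and 6 prove the remaining statements.

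## 2. From separated pairs to polytopes

Let $0\in\operatorname{int}K$, let $h_K$ be the support function, and let $0<\varepsilon<1$. For $y\ne0$ put
$$\operatorname{cap}_\varepsilon(y)=\{x\in K:\langle x,y\rangle\ge(1-\varepsilon)h_K(y)\}.$$
The convex hull of a finite subset of $K$ contains $(1-\varepsilon)K$ exactly when the subset meets all these caps.

A *normal pair* is a pair $(x,y)\in K\times K^\circ$ with $\langle x,y\rangle=1$. For two normal pairs,
$$\langle x-x',y-y'\rangle=(1-\langle x,y'\rangle)+(1-\langle x',y\rangle), \tag{2}$$
and both summands are nonnegative. We use two parameters.

* $\alpha(K,\varepsilon)$ is the largest number of normal pairs with $\langle x_i-x_j,y_i-y_j\rangle\ge2\varepsilon$ for all $i\ne j$. It is finite by compactness.
* $\tau(K,\varepsilon)$ is the least $\tau\ge1$ such that, for every finitely supported probability measure $\nu$ on $\mathbb R^d\setminus\{0\}$, some $x\in K$ satisfies $\nu\{y:x\in\operatorname{cap}_\varepsilon(y)\}\ge1/\tau$.

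**Lemma 4.**

* (i) $N(K,2\varepsilon)\le\alpha(K,\varepsilon)$ *for* $\varepsilon<1/2$.
* (ii) $\tau(K,\varepsilon)\le2\alpha(K,\varepsilon)$.
* (iii) *Suppose $\varepsilon+\varepsilon'<1$, $\tau(K,\varepsilon)\le\tau$, and $N(K,\varepsilon')\le2^k\tau$ for an integer $k\ge1$. Then $N(K,\varepsilon+\varepsilon')\le4dk\tau$.*

Part (ii) is the fractional domination bound of [HLNT]. Part (iii) combines a half-space depth estimate as in [HLO], proved here by the sampling argument of [GW], with Rogers' trick as used in [NNR].

*Proof.* (i) Take a largest family in the definition of $\alpha$. For any normal pair $(x,y)$, some $i$ has $\langle x-x_i,y-y_i\rangle<2\varepsilon$. By (2), $x_i\in\operatorname{cap}_{2\varepsilon}(y)$.

(ii) Rescale the atoms $y_i$ of $\nu$ so that $h_K(y_i)=1$, and complete them to normal pairs $(x_i,y_i)$. Join $i$ and $j$ if $x_i\in\operatorname{cap}_\varepsilon(y_j)$ or $x_j\in\operatorname{cap}_\varepsilon(y_i)$. By (2), independent sets have size at most $\alpha=\alpha(K,\varepsilon)$. By (F3),
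$$\sum_i\nu_i\,\nu\{y:x_i\in\operatorname{cap}_\varepsilon(y)\}\ge\frac1{2\alpha},$$
so some $x_i$ works.

(iii) By the minimax theorem, for any finitely many caps there is a probability measure on $K$ giving each of them mass at least $1/\tau$. Caps are closed, so by weak compactness a single measure $\mu$ does this for all caps. Consequently, every closed half-space containing a point $w\in(1-\varepsilon)K$ has $\mu$-measure at least $1/\tau$.

Fix such a $w$. Let $X_1,X_2,\dots$ be independent with law $\mu$, and let $D_m$ be the distance from $w$ to $\operatorname{conv}(X_1,\dots,X_m)$. Suppose $D_m>0$, with nearest point $p$. Then $D_{m+1}<D_m$ whenever $\langle X_{m+1}-w,w-p\rangle\ge0$, which has conditional probability at least $1/\tau$.

On the other hand, by Carathéodory's theorem, at most $d+1$ of the first $m+1$ points have the property that deleting them increases the distance. By exchangeability,
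$$\tau^{-1}\,\mathbb P(D_m>0)\le\mathbb P(D_{m+1}<D_m)\le\frac{d+1}{m+1}.$$
For $m=\lfloor2(d+1)\tau\rfloor$ this gives $\mathbb P(D_m>0)\le1/2$. Using $k$ independent blocks, $\mathbb P(D_{km}>0)\le2^{-k}$.

Let $Q$ be a polytope with at most $2^k\tau$ vertices and $(1-\varepsilon')K\subset Q\subset K$. For some outcome, at most $\tau$ vertices of $(1-\varepsilon)Q$ lie outside $\operatorname{conv}(X_1,\dots,X_{km})$. Add these vertices to the sample. We get at most $km+\tau\le4dk\tau$ points of $K$ whose convex hull contains $(1-\varepsilon)Q\supset(1-\varepsilon-\varepsilon')K$. ∎

## 3. A packing bound for monotone sets

Recall that $\Delta_d$ is the supremum of the densities of ball packings that are periodic under some lattice $\ell\mathbb Z^d$.

**Lemma 5.** *A ball of radius $L$ contains at most $\Delta_d\,((L+2r)/r)^d$ points with mutual distances at least $2r$.*

*Proof.* Let $S\subset LB$ be such a set. Take independent uniform points $t_1,t_2,\dots$ in the torus $\mathbb R^d/\ell\mathbb Z^d$, where $\ell>2(L+2r)$. Keep a point of $t_k+S$ if it lies in none of the balls $t_j+(L+2r)B$ with $j<k$. The kept points are $2r$-separated, so there are at most $\Delta_d\ell^d/|rB|$ of them. With $p=|(L+2r)B|/\ell^d$, their expected number is $\#S\sum_{k\ge1}(1-p)^{k-1}=\#S/p$. Comparing the two quantities proves the lemma. ∎

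**Proposition 6.** *Let $0<\eta\le1/2$ and $0<r\le\eta^{10}$. Let $A,A'\subset B$ be nonempty compact convex sets. Suppose that $(x_i,y_i)\in A\times A'$, $1\le i\le n$, satisfy $\langle x_i-x_j,y_i-y_j\rangle\ge r^2$ for $i\ne j$. Then*
$$n\le2e^{102\eta d}\,\Delta_d\Big(\frac2r\Big)^d\frac{\sqrt{|A+\eta B|\,|A'+\eta B|}}{|B|}.$$

The starting point is a form of Minty's change of variables. For every positive definite matrix $M$ and $i\ne j$,
$$\big|M^{1/2}(x_i-x_j)+M^{-1/2}(y_i-y_j)\big|^2\ge4\langle x_i-x_j,y_i-y_j\rangle\ge4r^2. \tag{3}$$
We let $M$ vary slowly from place to place, as the derivative of a smoothed Brenier map. The use of sums of monotone maps is in the spirit of [ADM].

*Proof.* Put $\Omega=A+\eta B$, $\Omega'=A'+\eta B\subset2B$ and $J=|\Omega'|/|\Omega|\le(2/\eta)^d$. Take $g$ from (F1). Set
$$\kappa=\eta/2,\quad\sigma=\eta^2,\quad\delta=\eta^6,\quad\lambda=6\eta^8,\quad L=\eta^9,\quad s=\sqrt{\sigma^2+\delta^2}.$$
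Let $\xi$ be a standard Gaussian vector and $G=\xi/\sqrt d$, so that $\mathbb E|G|^2=1$. For $t>0$ let
$$T_t(x)=\mathbb E\,\nabla g(x+tG).$$
This is the gradient of a smooth convex function, and it takes values in $\Omega'$. Define
$$M(u)=DT_\sigma(u)+\kappa I,\qquad b(u)=T_\sigma(u)+\frac{\delta^2}d\sum_l\partial_l^2T_\sigma(u)+\kappa u,$$
$$w_i=y_i+T_s(x_i)+\kappa x_i,\qquad z_i(u)=y_i+b(u)+M(u)(x_i-u).$$
By monotonicity, $\langle w_i-w_j,x_i-x_j\rangle\ge\kappa|x_i-x_j|^2$. Also $\kappa+\lambda\le\eta$. Therefore
$$|w_i-w_j|\ge\kappa|x_i-x_j|,\qquad w_i+\lambda B\subset\Omega'+\Omega'=2\Omega'. \tag{4}$$

**Step 1: the trace and determinant of $M$.** Gaussian integration by parts gives
$$\operatorname{tr}DT_\sigma(u)=\frac d\sigma\,\mathbb E\langle\nabla g(u+\sigma G),G\rangle\le\frac{2d}\sigma.$$
Hence
$$\operatorname{tr}M(u)\le3d/\eta^2\quad\text{for all }u. \tag{5}$$

The distributional Hessian of a convex function dominates its Alexandrov Hessian. Thus $M(u)\succeq\mathbb E[\kappa I+D^2g(u+\sigma G)]$.

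Let $u\in A+\frac\eta2B$. By Markov's inequality, $p:=\mathbb P(u+\sigma G\notin\Omega)\le(2\sigma/\eta)^2=4\eta^2$. Concavity of $\log\det$ gives
$$\log\det M(u)\ge(1-p)\log J+pd\log\kappa\ge\log J-8\eta^2d\log(2/\eta).$$
Since $\eta\log(2/\eta)\le1$, we obtain
$$\det M(u)\ge e^{-8\eta d}J\quad\text{for }u\in A+\tfrac\eta2B. \tag{6}$$

**Step 2: a dimension-free linearization estimate.** We claim that
$$\mathbb E\,|z_i(x_i+\delta G)-w_i|^2\le4\eta^{16}. \tag{7}$$
Let $\psi(\xi)=\nabla g(x_i+s\xi/\sqrt d)$, and let $\psi=\sum_{k\ge0}\psi_k$ be its Hermite expansion by degree. Then $\psi_0=T_s(x_i)$ and $\sum_k\mathbb E|\psi_k|^2\le4$.

Put $\phi(\xi)=T_\sigma(x_i+\delta\xi/\sqrt d)$ and $q=\delta/s\le\eta^4$. Mehler's formula gives $\phi=\sum_kq^k\psi_k$. The operator $\sum_l\partial_l^2-\xi\cdot\nabla$ multiplies $\psi_k$ by $-k$. In the difference $z_i-w_i$ the terms containing $\kappa$ cancel, so
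$$z_i(x_i+\delta G)-w_i=\phi+\sum_l\partial_l^2\phi-\xi\cdot\nabla\phi-\psi_0=\sum_{k\ge2}(1-k)q^k\psi_k.$$
Since $q\le1/2$, we have $(k-1)q^k\le q^2$ for $k\ge2$. Orthogonality now gives (7).

**Step 3: large sets $W_i$.** Let $V,V'$ be uniform in $B$, and let $\varrho=\delta\chi_{d+2}/\sqrt d$, where $\chi_{d+2}$ is the length of a standard Gaussian vector in $\mathbb R^{d+2}$. Take all three independent.

The first $d$ coordinates of a uniform point of $S^{d+1}$ are uniform in $B$. Hence $\varrho V$ has the law of $\delta G$. Moreover, $\mathbb E\varrho^{-2}=\delta^{-2}$ and $\mathbb E\varrho^2\le2\delta^2$, so
$$\mathbb P\big(\varrho\notin[\delta/4,4\delta]\big)\le\tfrac1{16}+\tfrac18.$$

For a given $i$, put
$$u=x_i+\varrho V,\qquad z=z_i(u)+LM(u)^{1/2}V'.$$
The vector $V'$ is centered with covariance $I/(d+2)$. By (5) and (7),
$$\mathbb E|z-w_i|^2\le4\eta^{16}+3L^2/\eta^2=7\eta^{16}.$$
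Thus $\mathbb P(|z-w_i|>\lambda)\le7/36<1/4$. Summing over $i$ and conditioning on $\varrho$, we find a value $\varrho\in[\delta/4,4\delta]$, fixed from now on, for which
$$\sum_i\mathbb P\big(|z-w_i|\le\lambda\mid\varrho\big)\ge n/2.$$

Define compact subsets of $\mathbb R^d\times\mathbb R^d$ by
$$W_i=\big\{(u,z):\ |u-x_i|\le\varrho,\ \ z\in z_i(u)+LM(u)^{1/2}B,\ \ |z-w_i|\le\lambda\big\}.$$
On its support, the conditional density of $(u,z)$ equals $\big(|\varrho B||LB|\sqrt{\det M(u)}\big)^{-1}$. Since $\varrho\le4\delta\le\eta/2$, estimate (6) applies, and
$$\sum_i|W_i|\ge\frac n2\,|\varrho B|\,|LB|\,e^{-4\eta d}\sqrt J. \tag{8}$$

**Step 4: multiplicity and union.** Fix $(u,z)$. For the indices $i$ with $(u,z)\in W_i$, the points $M(u)^{-1/2}(z_i(u)-z)$ lie in $LB$. By (3), they are $2r$-separated. By Lemma 5 and $r\le\eta L$, the number of these indices is at most
$$\Delta_d(L/r)^de^{2\eta d}. \tag{9}$$

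Now fix only $z$. By (4), the section $\{u:(u,z)\in\bigcup_iW_i\}$ is empty unless $z\in2\Omega'$. Again by (4), the points $x_i$ with $|z-w_i|\le\lambda$ are within $2\lambda/\kappa=24\eta^7\le96\eta\varrho$ of each other. So the section lies in a ball of radius $(1+96\eta)\varrho$, and
$$\Big|\bigcup_iW_i\Big|\le2^d|\Omega'|\,e^{96\eta d}\,|\varrho B|. \tag{10}$$

The sum $\sum_i|W_i|$ is at most the product of the bounds (9) and (10). Comparing with (8), and using $|\Omega'|/\sqrt J=\sqrt{|\Omega||\Omega'|}$, proves the proposition. ∎

## 4. Proof of Theorem 1

### The upper bound

We first show that, for a suitable absolute constant $C$ and all $0<\varepsilon<1$,
$$\alpha(K,\varepsilon)\le\Psi(\varepsilon):=Cd\exp(Cd\varepsilon^{1/140})\,v(K)\,\Delta_d\,(2/\varepsilon)^{(d-1)/2}. \tag{11}$$
Both sides are linear invariants, so we may put $K$ in the position of (F2). Set
$$\eta=\varepsilon^{1/20},\qquad R=\eta^{-3/7},\qquad\gamma=R^{-1/3}=\eta R^2=\varepsilon^{1/140}.$$
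Since $\alpha$ is nonincreasing in $\varepsilon$, it suffices, after enlarging $C$, to treat $\varepsilon$ below an absolute constant. We may thus assume $\eta\le1/2$ and $R\ge\max(R_0,2)$.

Take $\alpha=\alpha(K,\varepsilon)$ normal pairs as in the definition, and put $a=(1-1/d)\sqrt{2\varepsilon}$. Let $t$ range over
$$\{1,\,1-a,\,1-2a,\dots\}\cap[1-1/d,\,1],$$
a set with at least $1/(da)$ elements. The pairs $(tx_i,ty_i)$ lie in $K\times K^\circ$. For $(t,i)\ne(t',j)$,
$$\langle tx_i-t'x_j,\,ty_i-t'y_j\rangle=(t-t')^2+tt'\langle x_i-x_j,y_i-y_j\rangle\ge a^2.$$

Cover each of $K$ and $K^\circ$ by at most $e^{C\gamma d}$ balls of radius $R$. Consider the pairs lying in one product $(p+RB)\times(p'+RB)$. Subtract $(p,p')$ and divide by $R$. Proposition 6 then applies with
$$A=\frac{K-p}R\cap B,\qquad A'=\frac{K^\circ-p'}R\cap B,\qquad r=\frac aR\le\sqrt\varepsilon=\eta^{10}.$$
By (F2),
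$$R^d|A+\eta B|\le|K+\eta RB|\le\mathcal N(B,RK)\,(1+\eta R^2)^d|K|\le e^{C\gamma d}|K|.$$
The same estimate holds for $A'$ and $K^\circ$. Summing over all products of balls, and using $\eta\le\gamma$, we get
$$\frac\alpha{da}\le2e^{C\gamma d}\,\Delta_d\,(2/a)^d\,v(K).$$
Since $(2/a)^{d-1}\le e\,(2/\varepsilon)^{(d-1)/2}$, this proves (11).

Now put $\varepsilon_1=(1-1/d)\varepsilon$ and $\tau=2\Psi(\varepsilon_1)$. Lemma 4(ii) gives $\tau(K,\varepsilon_1)\le\tau$. Lemma 4(i) gives
$$N(K,\varepsilon/d)\le\Psi\big(\varepsilon/(2d)\big)\le(2d)^{d/2}\tau\le2^{d^2}\tau.$$
By Lemma 4(iii) with $k=d^2$,
$$N(K,\varepsilon)\le4d^3\tau\le8\sqrt e\,d^3\,\Psi(\varepsilon).$$
This is the claimed upper bound.

### The lower bound

We first check that $\Delta_d\le3\Delta_{d-1}$. Take a periodic packing of balls of diameter $1$ in $\mathbb R^d$, with $\rho$ centers per unit volume. Some horizontal slab of width $d^{-1/2}$ contains at least $\rho d^{-1/2}$ centers per unit of horizontal volume. Their projections to $\mathbb R^{d-1}$ are $\sqrt{1-1/d}$-separated. Writing $\omega_d=|B|$, we get
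$$\Delta_{d-1}\ge\rho\,(ed)^{-1/2}\,2^{1-d}\omega_{d-1}.$$
The original density is $\rho2^{-d}\omega_d$, and $\omega_d\le\sqrt{2\pi/d}\,\omega_{d-1}$. The claim follows because $\sqrt{2\pi e}/2<3$.

Next we lift a packing to the sphere, as in [KL], and count convex coefficients, as in [HR]. Put $\varepsilon'=(1+1/d)\varepsilon$ and $h=\sqrt{\varepsilon'/2}$. By averaging over translates of packings, the ball of radius $\sqrt{1-h^2}$ about the origin of $\mathbb R^{d-1}$ contains a $2h$-separated set with at least
$$\Delta_{d-1}\Big(\frac{1-h^2}{h^2}\Big)^{(d-1)/2}$$
points. Lift these points vertically to the upper unit hemisphere, where their heights are at least $h$, and add their antipodes. The resulting set $\Sigma$ is $2h$-separated. Thus $\langle u,u'\rangle\le1-\varepsilon'$ for distinct $u,u'\in\Sigma$.

Let $K=\operatorname{conv}(\Sigma\cup(1-\varepsilon')B)$, a symmetric convex body. Write $x\in K$ as a convex combination of the points $u\in\Sigma$, with coefficients $\lambda_u$, and one point of $(1-\varepsilon')B$. Then
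$$\langle x,u\rangle\le1-\varepsilon'+\varepsilon'\lambda_u.$$
As $h_K(u)=1$, the condition $x\in\operatorname{cap}_\varepsilon(u)$ forces $\lambda_u\ge1/(d+1)$. Each point of $K$ therefore lies in at most $d+1$ of these caps. Hence
$$N(K,\varepsilon)\ge\frac{\#\Sigma}{d+1}\ge\frac{2\Delta_d}{3(d+1)}\Big(\frac2\varepsilon\cdot\frac{1-\varepsilon}{1+1/d}\Big)^{(d-1)/2}\ge\frac{e^{-d\varepsilon}}{4d}\,\Delta_d\Big(\frac2\varepsilon\Big)^{(d-1)/2}.$$
This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Alon [Al] bounded from below the rank of matrices with unit diagonal and small off-diagonal entries. Milo [Mi] linked such bounds to coarse approximation. We show that the Kabatiansky–Levenshtein exponent, classically a bound for Gram matrices, holds for these matrices without symmetry or positive definiteness.

**Proposition 7.** *For $0<t<1$, let $\beta_d(t)$ be the supremum of the sizes of finite families of pairs $(x_i,y_i)\in\mathbb R^d\times\mathbb R^d$ with $\langle x_i,y_i\rangle=1$ and $|\langle x_i,y_j\rangle|\le t$ for $i\ne j$. Then*
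$$\limsup_{d\to\infty}\tfrac1d\log\beta_d(t)\le\Lambda(1-t).$$

*Proof.* Fix $q\in(0,1)$ with $2q/(1+q^2)>t$, and fix $a>a'>q^2/(1-q^2)$. Put $k=\lceil ad\rceil$ and $D=\binom{d+k}d$.

Given $m$ pairs, let $\Sigma=\{\pm y_i\}$, a set of $2m$ points, and define $x(\pm y_i)=\pm x_i$. Then $\langle x(y),y\rangle=1$, and $\langle x(y),y'\rangle\le t$ for distinct $y,y'\in\Sigma$.

**Step 1: weights.** We use the rescaling idea of Barthe [Bar] and Forster [Fo]. For $S\subset\Sigma$, let $\operatorname{rk}S$ be the dimension of the space of restrictions to $S$ of polynomials of degree at most $k$. Choose a nonempty symmetric $S$ minimizing $\vartheta=\operatorname{rk}S/\#S$. Then $\vartheta\le D/(2m)$.

For $y\in S$, let $v_y\in\mathbb R^{\operatorname{rk}S}$ be the vector of values at $y$ of a basis of that space. For even functions $f:S\to\mathbb R$, put
$$\Phi(f)=\log\det\Big(\sum_{y\in S}e^{f(y)}v_yv_y^{\mathsf T}\Big)-\vartheta\sum_{y\in S}f(y).$$

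This function is bounded below. Indeed, choose a basis $(v_y)_{y\in I}$ greedily in decreasing order of $f$. Every superlevel set $S'$ of $f$ is symmetric, so
$$\#(I\cap S')=\operatorname{rk}S'\ge\vartheta\,\#S',$$
with equality for $S'=S$. Summation by parts gives $\sum_If\ge\vartheta\sum_Sf$. By the Cauchy–Binet formula, $\Phi(f)\ge2\log|\det(v_y)_{y\in I}|$, and there are only finitely many bases.

A smooth function that is bounded below has points where its gradient is arbitrarily small. Let
$$V_j=\{e^{f/2}p|_S:\deg p\le j\}\subset\mathbb R^S,$$
and let $P$ be the orthogonal projection onto $V_k$. Then $P_{-y,-y}=P_{yy}$, and the derivative of $\Phi$ in the common value $f(y)=f(-y)$ is $2(P_{yy}-\vartheta)$. We can therefore fix an even $f$ such that
$$P_{yy}\le2\vartheta\le D/m\qquad(y\in S). \tag{12}$$

**Step 2: a trace identity.** Let $\Pi_j$ be the orthogonal projection onto $V_j\ominus V_{j-1}$, where $V_{-1}=0$, and let $h_j$ be its rank. The reflection $y\mapsto-y$ acts isometrically on $\mathbb R^S$, preserves each $V_j$, and acts on $V_j/V_{j-1}$ by $(-1)^j$. So functions in the range of $\Pi_j$ have parity $(-1)^j$.

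Let $X_l$ and $Y_l$ be the operators of multiplication by the $l$-th coordinates of $x(y)$ and $y$. Then $\sum_lX_lY_l$ is the identity. Each $Y_l$ is self-adjoint, reverses parity, and maps $V_j$ into $V_{j+1}$. Hence $\Pi_iY_l\Pi_j=0$ unless $|i-j|=1$. Put $c_{-1}=0$ and
$$c_j=\sum_l\operatorname{tr}(X_l\Pi_jY_l\Pi_{j+1})=\sum_l\operatorname{tr}(X_l\Pi_{j+1}Y_l\Pi_j),$$
where the second equality follows by transposition. Then
$$h_j=\sum_l\operatorname{tr}(X_lY_l\Pi_j)=c_{j-1}+c_j.$$

Let $Q=\sum_{j\le k}q^j\Pi_j$, and put
$$Z=\operatorname{tr}Q^2=\sum_{j\le k}q^{2j}h_j=(1+q^2)\sum_{j<k}q^{2j}c_j+q^{2k}c_k.$$
We obtain
$$\sum_{y,y'}Q_{yy'}^2\langle x(y),y'\rangle=\sum_l\operatorname{tr}(X_lQY_lQ)=2\sum_{j<k}q^{2j+1}c_j=\frac{2q}{1+q^2}\,(Z-q^{2k}c_k). \tag{13}$$

With $S$ and $f$ fixed, this identity is valid for any $q$ and any cutoff in place of $k$. Its left side is at most $Z$, so the case $q=1$ shows that every $c_j\ge0$. In particular, $c_k\le h_k$.

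Return to our chosen $q$ and $k$. Since $Q=PQ$, the Cauchy–Schwarz inequality gives $(Q_{yy})^2\le P_{yy}\,(Q^2)_{yy}$. By (12), the diagonal terms on the left of (13) total at most $ZD/m$. The remaining terms total at most $tZ$. Hence
$$t+\frac Dm\ge\frac{2q}{1+q^2}\Big(1-\frac{q^{2k}h_k}Z\Big). \tag{14}$$

**Step 3: the last term is negligible.** We use Macaulay's standard monomials. Order the monomials by degree and then lexicographically. Call a monomial *standard* if its restriction to $S$ is not a linear combination of the restrictions of earlier monomials. There are $h_j$ standard monomials of degree $j$, and divisors of standard monomials are standard.

Count pairs $(y^\mu,l)$, where $y^\mu$ is standard of degree $j+1$, with weight $\mu_l$. The total weight is $(j+1)h_{j+1}$. Dividing by the $l$-th variable injects the pairs of positive weight into the pairs $(y^{\mu'},l)$, with $y^{\mu'}$ standard of degree $j$ and weight $\mu'_l+1$. Therefore
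$$(j+1)h_{j+1}\le(j+d)h_j.$$
For $j\ge a'd$, it follows that $q^{2j+2}h_{j+1}\le\zeta\,q^{2j}h_j$, where $\zeta=q^2(1+1/a')<1$. Thus
$$q^{2k}h_k/Z\le\zeta^{\,k-\lceil a'd\rceil}\longrightarrow0\qquad(d\to\infty).$$

By (14), $m=O(D)$ for large $d$, with constants depending only on $t,q,a,a'$. Also $\frac1d\log D\to(1+a)\log(1+a)-a\log a$. Finally, if $2q/(1+q^2)=\cos\theta$, then $q^2/(1-q^2)=(1-\sin\theta)/(2\sin\theta)$. Letting $q$ and $a$ decrease to their limiting values proves the proposition. ∎

*Proof of Theorem 2.* First let $K=-K$. Repeat the proof of Lemma 4(ii), now joining $i$ and $j$ when $|\langle x_i,y_j\rangle|$ or $|\langle x_j,y_i\rangle|$ is at least $1-\varepsilon$. Independent sets have size at most $\beta_d(1-\varepsilon)$. Choosing the better of the two points $\pm x_i$ at the end costs a factor $2$, so
$$\tau(K,\varepsilon)\le4\beta_d(1-\varepsilon). \tag{15}$$

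Now let $K$ have its centroid at the origin, and let $\varepsilon<1/2$. Given $\nu$, normalize its atoms $y_i$ and complete them to normal pairs $(x_i,y_i)$. Call $z\in K$ *good for $i$* if
$$2z-x_i\in K\quad\text{and}\quad\langle2z-x_i,y_i\rangle\ge0.$$
By (F4), a uniform point of $K$ is good for $i$ with probability at least $2^{-d}/e$. So some $z\in\operatorname{int}K$ is good for a set of indices of $\nu$-measure at least $2^{-d}/e$.

Consider the symmetric body $K_z=(K-z)\cap(z-K)$, a translated Macbeath region. If $z$ is good for $i$, then $x_i-z\in K_z$ and $\langle z,y_i\rangle\ge1/2$. Hence every point $p$ in the $2\varepsilon$-cap of $K_z$ in direction $y_i$ satisfies $z+p\in K$ and
$$\langle z+p,y_i\rangle\ge\langle z,y_i\rangle+(1-2\varepsilon)(1-\langle z,y_i\rangle)\ge1-\varepsilon.$$
Apply (15) to $K_z$ and to $\nu$ conditioned on the good indices. This gives
$$\tau(K,\varepsilon)\le4e\,2^d\beta_d(1-2\varepsilon). \tag{16}$$

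For any fixed small $\varepsilon'>0$, Theorem 1 gives $N(K,\varepsilon')\le2^k$ with $k=O_{\varepsilon'}(d)$. By Lemma 4(iii),
$$N(K,\varepsilon)\le O_{\varepsilon'}(d^2)\,\tau(K,\varepsilon-\varepsilon').$$
Combine this with (15), (16) and Proposition 7. Letting $\varepsilon'\to0$ and using the continuity of $\Lambda$ proves both assertions. ∎

## 6. Proof of Corollary 3

By (F5), $2^{d/2}\Delta_d\le2^{-0.099d+o(d)}$, and $2^{-0.099}<0.934$. Part (a) follows from Theorem 1 by choosing $\varepsilon_0$ small enough.

For the other parts, we claim that
$$\Lambda(\varepsilon)<\tfrac12\log(1/\varepsilon)\qquad(0<\varepsilon<1). \tag{17}$$
Write $\varepsilon=(1-q)^2/(1+q^2)$ with $0<q<1$. Since $\log(1/q)\le(1-q^2)/(2q)$,
$$\Lambda(\varepsilon)=-\log(1-q^2)+\frac{2q^2}{1-q^2}\log\frac1q\le-\log(1-q^2)+q.$$
Hence
$$\tfrac12\log(1/\varepsilon)-\Lambda(\varepsilon)\ge\tfrac12\log(1+q^2)+\log(1+q)-q.$$
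The right side vanishes at $q=0$ and has derivative $\frac q{1+q^2}-\frac q{1+q}>0$ on $(0,1)$. This proves (17).

By (17), continuity, and $\sqrt2<3/2$, there is $c>0$ such that, for $\varepsilon_0\le\varepsilon<1/2$,
$$\Lambda(\varepsilon)\le\tfrac12\log\tfrac1\varepsilon-c,\qquad\log2+\Lambda(2\varepsilon)\le\log\tfrac32+\tfrac12\log\tfrac1\varepsilon-c.$$
Apply Theorem 2 at the finitely many points $\varepsilon_0e^{cj}<1/2$, $j=0,1,\dots$, and use monotonicity in $\varepsilon$. For all $d$ above an absolute constant and all $\varepsilon\in[\varepsilon_0,1/2)$, we get
$$N_d^{\rm s}(\varepsilon)\le\varepsilon^{-d/2},\qquad N_d(\varepsilon)\le(3/2)^d\varepsilon^{-d/2}.$$
The extra factor $\varepsilon^{-1/2}\le\varepsilon_0^{-1/2}$ is absorbed into $C$. Theorem 1 covers the finitely many remaining dimensions, and (a) covers $\varepsilon\le\varepsilon_0$. This proves (b) and (c). ∎
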